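\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title[Rellich's conjecture for variable mean curvature]{Rellich's conjecture for variable mean curvature: a counterexample and the sharp order of pinching}
\author{Claude}
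\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Jordan curve bounds two discs of any small constant mean curvature $H_0>0$. We show that this statement, known as Rellich's conjecture, is false for variable mean curvature. Given a smooth Jordan curve, we construct real analytic functions $H=H_0+O(H_0^2)$ for which the curve bounds no large $H$-surface of any area or genus. If the curve is a circle, it bounds exactly one $H$-disc. The exponent $2$ is optimal: every smooth nonplanar Jordan curve bounds a large $H$-disc whenever $H_0$ is small and $\|H-H_0\|_\infty\le aH_0^2$, where $a>0$ depends only on the curve.
\end{abstract}
\maketitle

\section{Introduction}

Let $B\subset\CC$ be the open unit disc with coordinate $z=x+iy$ and let $H\colon\R^3\to\R$ be a given function. A conformal solution $u\colon B\to\R^3$ of the $H$-system
\begin{equation}\label{system}
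\Delta u=2H(u)\,u_x\wedge u_y
\end{equation}
parametrizes, away from its branch points, a surface with mean curvature $H(p)$ at each of its points $p$. Such surfaces describe interfaces under a pressure difference proportional to $H$. We refer to Bethuel-Caldiroli-Guida \cite{BCG} for a survey.

We study the number of solutions of the Plateau problem
\begin{equation}\label{problem}
\begin{aligned}
&\Delta u=2H(u)\,u_x\wedge u_y,\qquad u_z\cdot u_z=0\qquad\text{in }B,\\
&u|_{\partial B}\text{ is a weakly monotone, orientation preserving parametrization of }\Gamma,
\end{aligned}
\end{equation}
where $4u_z\cdot u_z=|u_x|^2-|u_y|^2-2i\,u_x\cdot u_y$. Writing $\BB_r=\{p\in\R^3:|p|\le r\}$, our hypotheses are:
\begin{enumerate}
\item[(A)]
\begin{enumerate}
\item[(i)] $\Gamma\subset\BB_1$ is an oriented regular Jordan curve of class $C^3$ with length $L$;
\item[(ii)] $H\in C^1(\R^3)$ and $\|H\|_\infty<1$.
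\end{enumerate}
\end{enumerate}
Solutions are understood in $C^2(B)\cap C(\overline B)\cap W^{1,2}(B)$. A solution is called \emph{small} if its image lies in $\BB_1$ and \emph{large} otherwise.

Under (A), a small solution exists by Hildebrandt \cite{Hi1,Hi2}. Rellich conjectured that there is a second solution if $H$ is a small nonzero constant. This was proved by Brezis-Coron \cite{BC} and, independently, by Struwe \cite{St1,St2} and Steffen \cite{Ste}. For variable $H$, second solutions of the Dirichlet or Plateau problem were found by Struwe \cite{St3}, Wang \cite{Wa}, Bethuel-Rey \cite{BR} and Jakobowsky \cite{Ja1,Ja2}. In these works $H$ lies in a neighborhood of a constant $H_0\ne0$, and the neighborhood depends on $H_0$ and on the boundary data. As far as we know, it has remained open whether Rellich's conjecture holds for all $H$ in (A) with $\inf H>0$, or at least when $\sup H/\inf H$ is close to $1$. Our first result answers both questions in the negative.

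\begin{theorem}\label{thm1}
Let \textnormal{(A)(i)} hold. For every sufficiently small $H_0>0$ there is a real analytic function $H$ with
\[
\|D^j(H-H_0)\|_\infty\le C_jLH_0^{j+2}\qquad\text{for all }j\ge0,
\]
where $C_j$ depends only on $j$, such that the following assertions hold.
\begin{enumerate}
\item[\textnormal{(i)}] Problem \eqref{problem} has no large solution. The same is true if $\overline B$ is replaced by any compact connected Riemann surface with one boundary component.
\item[\textnormal{(ii)}] Suppose that $\Gamma=\{p\in\partial\BB_1:p_3=f(p)\}$, where $f\in C^3(\R^3)$ and $\|f\|_{C^2}$ is smaller than an absolute constant. Then \eqref{problem} has exactly one solution up to conformal automorphisms of $B$. In particular, this applies to the unit circle.
\end{enumerate}
\end{theorem}

The same construction applies to the Dirichlet problem.

\begin{theorem}\label{thm2}
There are $c_0,\eps_0>0$ and real analytic functions $\cH_\eps$, $0<\eps\le\eps_0$, with $\|\cH_\eps-1\|_{C^j(\R^3)}\le C_j\eps$ for all $j\ge0$, having the following property. If $\gamma\in C^3(\partial B,\R^3)$ and $\|\gamma\|_\infty+\|\gamma'\|_2\le c_0\eps$, then \eqref{system} with $H=\cH_\eps$ has exactly one solution $u\in C^2(\overline B)$ with $u=\gamma$ on $\partial B$.
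\end{theorem}

Our last result shows that the order $H_0^2$ in Theorem \ref{thm1} cannot be improved.

\begin{theorem}\label{thm3}
Let \textnormal{(A)(i)} hold and suppose that $\Gamma$ does not lie in a plane. Then there are $a,\delta_0>0$ such that problem \eqref{problem} has a large solution, and hence at least two solutions, whenever $0<H_0<\delta_0$ and $H\in C^1(\R^3)$ satisfies $\|H-H_0\|_\infty\le aH_0^2$.
\end{theorem}

\begin{remark}
Let $\alpha(\Gamma,H_0)$ be the radius of the largest $L^\infty$-ball about $H_0$ in which every $H$ of class $C^1$ admits a large solution. For nonplanar $\Gamma$ and small $H_0$ we obtain
\[
aH_0^2\le\alpha(\Gamma,H_0)\le C_0LH_0^2 .
\]
For planar curves we prove only the upper bound. Our counterexamples have no limit at infinity, and we do not know whether asymptotically constant ones exist.
\end{remark}

The closest earlier result is due to Caldiroli-Musina \cite{CM}. They found functions $H$ close to a constant for which the Dirichlet problem with small data has no large solution at the mountain pass level. Their blow-up analysis concerns solutions of bounded energy, whereas Theorems \ref{thm1} and \ref{thm2} cover all energies. For the analogous problem of plane curves with prescribed curvature, two solutions were obtained by Schneider \cite{Sch}.

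Section \ref{sec2} collects the tools we need, and Section \ref{sec3} contains the proofs. Nonexistence follows from a version of the classical balancing argument, see Heinz \cite{He}. We replace the constant vector field by one that preserves the weighted volume $H\,dp$ and strictly increases the area of every surface. For existence we attach a sphere to a minimal disc, as in Wente \cite{We2} and Brezis-Coron \cite{BC}. After rescaling to $H\approx1$, this gains an energy of order $H_0^2$, while moving the sphere away from the curve may gain the much larger amount $aH_0$. The usual comparison with the first level of noncompactness is therefore not available. Instead, we restrict the mountain pass construction to maps in which the sphere and the disc interact sufficiently strongly, and show that this constraint is not active.

\section{Preliminaries}\label{sec2}

We denote the $L^r$-norm by $\|\cdot\|_r$ and the standard basis of $\R^3$ by $e_1,e_2,e_3$. Automorphisms of $B$ are always conformal. Every solution of \eqref{system} satisfies
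\begin{equation}\label{maxp}
\Delta|u|^2\ge2\big(1-|H(u)||u|\big)|\nabla u|^2 .
\end{equation}
In the next proposition, (i) is due to Rivi\`ere \cite{Ri} and M\"uller-Schikorra \cite{MS}, (ii) can be found in Dierkes-Hildebrandt-Tromba \cite[Section 2.3]{DHT}, and (iii) is the monotonicity formula, see Simon \cite[\S17]{Si}.

\begin{proposition}\label{basic}
Let $H\in C^1(\R^3)$ be bounded and let \textnormal{(A)(i)} hold.
\begin{enumerate}
\item[\textnormal{(i)}] A weak solution $u\in W^{1,2}(B)$ of \eqref{system} with continuous trace belongs to $C^2(B)\cap C(\overline B)$.
\item[\textnormal{(ii)}] Solutions of \eqref{problem}, on $B$ or on a bordered Riemann surface, are $C^2$ up to the boundary.
\item[\textnormal{(iii)}] Let $\Sigma$ be a compact connected Riemann surface with boundary and let $v\in C^2(\Sigma,\R^n)$ be conformal with $|\Delta v|\le2|\nabla v|^2$. If $v(z_0)$ has distance at least $1/4$ from $v(\partial\Sigma)$, then
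\[
\int_{\{|v-v(z_0)|<1/4\}}|\nabla v|^2\ge\frac{\pi}{8e}.
\]
\end{enumerate}
\end{proposition}

For bounded $\R^3$-valued maps with square integrable gradient, on $B$ or on $\CC$, we put
\[
D(u)=\frac12\int|\nabla u|^2,\qquad T(u,v,w)=\frac12\int u\cdot(v_x\wedge w_y+w_x\wedge v_y),\qquad V(u)=\frac13T(u,u,u).
\]
Let $\cW=W^{1,2}_0(B,\R^3)\cap C(\overline B,\R^3)$. Its elements are extended by zero to $\CC$. The following facts are due to Wente \cite{We1}, see also Brezis-Coron \cite[Appendix]{BC}.

\begin{proposition}\label{wente}
If $u,v,w$ are defined on $\CC$, or if they are defined on $B$ and one of them has zero trace, then $T(u,v,w)$ is symmetric in its arguments and
\begin{equation}\label{W}
|T(u,v,w)|\le C\|\nabla u\|_2\|\nabla v\|_2\|\nabla w\|_2 .
\end{equation}
Moreover, the solution of $\Delta\ph=v_x\wedge v_y$ in $B$ with zero trace satisfies $\|\ph\|_\infty\le CD(v)$.
\end{proposition}

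Let $\omega(z)=(2x,2y,|z|^2-1)/(1+|z|^2)$, let $d\sigma=4(1+|z|^2)^{-2}dx\,dy$ be the spherical measure on $\CC$, and let $\|\cdot\|_\sigma$ be the norm of $L^2(\sigma)$. For $R\in SO(3)$ we set $U=U_R=R(\omega-e_3)$. Then $U$ solves \eqref{system} with $H=1$, and
\[
|U|=\frac{2}{\sqrt{1+|z|^2}},\quad U_x\wedge U_y\,dx\,dy=-R\omega\,d\sigma,\quad D(U)=4\pi,\quad V(U)=-\frac{4\pi}3 .
\]
Consequently,
\begin{equation}\label{bubble}
\begin{gathered}
D(U+v)+2V(U+v)=\frac{4\pi}3+D(v)+2T(U,v,v)+2V(v),\\
|T(U,v,v')|\le C\|v\|_\sigma\|\nabla v'\|_2 .
\end{gathered}
\end{equation}
For $0<\rho\le1/2$ we have the Poincar\'e inequalities
\begin{align}
\|v\|_\sigma&\le C|\log\rho|^{1/2}\|\nabla v\|_2&&\text{if }v=0\text{ for }|z|\ge1/\rho,\label{P1}\\
\|v\|_\sigma&\le C\rho\|\nabla v\|_2&&\text{if }v=0\text{ for }|z|\le1/\rho.\label{P2}
\end{align}
The first follows by estimating the mean of $v$ over $\partial B$ along rays. The second is the Poincar\'e inequality on a small spherical cap.

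We also need the stability of the isoperimetric inequality for parametrized surfaces.

\begin{proposition}\label{stability}
Let $w\in\cW$ and $V(w)=-4\pi/3$. Then $D(w)\ge4\pi$. After composing $w$ with an automorphism of $B$, there are $\rho>0$ and $R\in SO(3)$ such that
\[
w(\rho\,\cdot)=U_R+v,\qquad\|\nabla v\|_2^2\le C\big(D(w)-4\pi\big).
\]
\end{proposition}

\begin{proof}
By Luckhaus-Zemas \cite[Theorem 1.4]{LZ}, in the form given by Guerra-Lamy-Zemas \cite[Proposition 1.1 and Theorem 1.3]{GLZ}, we have $D(w)\ge4\pi$, and $\|\nabla(w-M)\|_2^2\le C(D(w)-4\pi)$ for some conformal diffeomorphism $M\colon\CC\cup\{\infty\}\to\partial\BB_1$. We may assume that $M$ has the orientation of $\omega$. Indeed, this is forced by \eqref{W} if $D(w)-4\pi$ is small, and otherwise $M=\omega$ will do. Choose $R$ and $\rho$ such that $R\omega(\cdot/\rho)$ maps $B$ onto the spherical cap $M(B)$. The two maps then differ by an automorphism of $B$.
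\end{proof}

Let $\cC$ be the set of harmonic maps $h\in W^{1,2}(B)\cap C(\overline B)$ that satisfy the boundary condition in \eqref{problem}. Note that $|h|\le1$. We put
\[
d=\inf_\cC D,\qquad\Lambda(h,R)=h_x(0)\cdot Re_1+h_y(0)\cdot Re_2 .
\]

\begin{lemma}\label{class}
\begin{enumerate}
\item[\textnormal{(i)}] If $h_n\in\cC$, $\sup_nD(h_n)<\infty$ and $\inf_n|\nabla h_n(0)|>0$, then a subsequence converges uniformly on $\overline B$ to some $h\in\cC$.
\item[\textnormal{(ii)}] If $\Gamma$ is nonplanar, there is $\lambda>0$ such that for every $R\in SO(3)$ some $h_R\in\cC$ satisfies $D(h_R)=d$ and $\Lambda(h_R,R)\ge\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Write $h_n=h_n^*\circ M_n$, where $h_n^*$ satisfies a fixed three-point condition and $M_n$ is an automorphism. By the Courant-Lebesgue lemma, a subsequence of $h_n^*$ converges uniformly to an element of $\cC$, see Dierkes-Hildebrandt-Sauvigny \cite[Chapter 4]{DHS}. If $|M_n(0)|\to1$ along a subsequence, then $h_n$ subconverges locally uniformly to a constant, which is excluded. So $M_n$ subconverges to an automorphism.

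(ii) Let $h\in\cC$ be a Douglas-Rad\'o solution, so that $D(h)=d$ and $h_z\cdot h_z=0$. Put $F=h\cdot Re_1+i\,h\cdot Re_2$. Then $\Lambda(h,R)=2\re F_z(0)$ and $(h_z\cdot Re_3)^2=-F_z\overline{F_{\bar z}}$. As $\Gamma$ is nonplanar, $h\cdot Re_3$ is not constant, so $F_z\not\equiv0$. After composing $h$ with an automorphism we have $F_z(0)>0$. The same $h$ works for all nearby $R$, and $SO(3)$ is compact.
\end{proof}

Finally, for $\mu\in C_c^\infty(B,\CC)$ with $\|\mu\|_\infty\le1/2$, let $G^\mu$ be the inverse of the diffeomorphism of $\overline B$ that has Beltrami coefficient $\mu$ and fixes $1,i,-1$. The map $\mu\mapsto G^\mu\in C^1(\overline B)$ is continuous on finite-dimensional spaces of coefficients, see Earle-Schatz \cite{ES}. A change of variables gives
\begin{equation}\label{beltrami}
D(u\circ G^\mu)=2\int_B\frac{|u_z-\bar\mu u_{\bar z}|^2}{1-|\mu|^2}=D(u)-4\re\int_B\mu\,u_z\cdot u_z+O\big(\|\mu\|_\infty^2D(u)\big).
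\end{equation}

\section{Proofs of the main results}\label{sec3}

Both nonexistence results rest on the following lemma.

\begin{lemma}\label{field}
There are $\eps_0>0$ and real analytic functions $\cH_\eps\colon\R^3\to[1/2,2]$, $0<\eps\le\eps_0$, with $\|\cH_\eps-1\|_{C^j}\le C_j\eps$ for all $j\ge0$, such that the following holds. If $\Sigma$ is a compact Riemann surface with boundary and $u\in C^2(\Sigma)$ solves \eqref{system} with $H=\cH_\eps$ and $u(\partial\Sigma)\subset\BB_1$, then
\begin{equation}\label{flux}
\int_{\{|u|\le1\}}|\nabla u|^2\le\frac C\eps\int_{\partial\Sigma}|\nabla u|+20\int_\Sigma|u_z\cdot u_z|
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
For $0<\eps\le1$ consider the vector field
\[
X(p)=e_3+\frac{\eps p}{1+|p|^2}.
\]
It satisfies $|X|\le2$, $X\cdot e_3\ge1/2$ and $|D^jX(p)|\le C_j\eps/(1+p_3^2)$ for $j\ge1$. So its flow $\Phi_t$ is complete and real analytic, and
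\begin{equation}\label{orbit}
\int_\R|D^jX|(\Phi_t(p))\,dt\le C_j\eps\qquad\text{for all }p\in\R^3,\ j\ge1 .
\end{equation}
Gronwall's lemma and induction on $j$ give $|D^j\Phi_t|\le C_j$ for $j\ge1$, uniformly in $t$. The orbit of $p$ meets the plane $\{p_3=0\}$ at a unique time $\tau(p)$. By the implicit function theorem, $\tau$ is real analytic and $|D^j\tau|\le C_j$ for $j\ge1$. We define
\[
\cH_\eps(p)=\exp\int_0^{\tau(p)}(\dv X)(\Phi_t(p))\,dt .
\]
The bounds on $\cH_\eps$ follow from \eqref{orbit} if $\eps_0$ is small. Differentiating along orbits, we get $X\cdot\nabla\log\cH_\eps=-\dv X$, that is, $\dv(\cH_\eps X)=0$. By the Poincar\'e lemma, $\cH_\eps X=\operatorname{curl}Y$ for a smooth field $Y$ on $\R^3$ with $|Y|\le C$ on $\BB_1$.

We multiply \eqref{system} by $X(u)$ and apply Stokes' theorem. This gives
\begin{equation}\label{balance}
\int_\Sigma\big(DX(u)u_x\cdot u_x+DX(u)u_y\cdot u_y\big)=\int_{\partial\Sigma}X(u)\cdot\partial_nu-2\int_{\partial\Sigma}Y(u)\cdot du\le C\int_{\partial\Sigma}|\nabla u| .
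\end{equation}
The symmetric matrix $DX(p)$ has the double eigenvalue $\eps/(1+|p|^2)$ and the eigenvalue $\eps(1-|p|^2)/(1+|p|^2)^2$. Hence its operator norm is at most $\eps$, and its trace on any plane is at least $2\eps/(1+|p|^2)^2$. The singular values $s_1\ge s_2$ of $\nabla u$ satisfy $s_1^2+s_2^2=|\nabla u|^2$ and $s_1^2-s_2^2=4|u_z\cdot u_z|$. So the first integrand in \eqref{balance} is at least
\[
\frac{2\eps s_2^2}{(1+|u|^2)^2}-\eps(s_1^2-s_2^2)\ge\frac\eps4|\nabla u|^2\,\mathbf 1_{\{|u|\le1\}}-5\eps|u_z\cdot u_z| ,
\]
and \eqref{flux} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\eps=ALH_0$, where $A$ is a large absolute constant. Let $H_0\le1/4$ be so small that $\eps\le\eps_0$, and define $H(p)=H_0\cH_\eps(H_0p)$. The bounds on $H-H_0$ follow from Lemma \ref{field}.

(i) Let $u$ be a solution on $\Sigma$. Then $v=H_0u$ is a conformal solution of the $\cH_\eps$-system, $v(\partial\Sigma)\subset\BB_{1/4}$ and $\int_{\partial\Sigma}|\nabla v|=\sqrt2LH_0$. By \eqref{flux},
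\[
\int_{\{|v|\le1\}}|\nabla v|^2\le\frac CA<\frac\pi{8e}.
\]
Proposition \ref{basic}(iii) shows that $|v|$ never takes the value $1/2$. As $\Sigma$ is connected, $|v|<1/2$. Then $|v|^2$ is subharmonic by \eqref{maxp}. Hence $|v|\le H_0$, and $u$ is small.

(ii) Existence is Hildebrandt's theorem. Let $\eta$ be an upper bound for $\|f\|_{C^2}$ and $\|H\|_{C^1}$. It suffices to show that small solutions are unique if $\eta$ is small. After a rotation we may assume that $\Gamma$ runs counterclockwise about $e_3$.

Let $u$ be a small solution. By \eqref{maxp}, $\Delta|u|^2\ge|\nabla u|^2$. Integration gives $\int_B|\nabla u|^2\le2L$, and the Hopf lemma gives $u\cdot u_r>0$ on $\partial B$. In particular, there are no boundary branch points. With $F(p)=p_3-f(p)$ we have $|\Delta F(u)|\le C\eta|\nabla u|^2$, so $|F(u)|\le C\eta(1-|u|^2)$ by the maximum principle. Therefore $|\nabla F(u)\cdot u_r|\le C\eta|u_r|$ on $\partial B$. The conormal $u_r/|u_r|$ is thus orthogonal to $\Gamma$, horizontal up to $O(\eta)$, and has positive scalar product with $u$. Since $\Gamma$ is $O(\eta)$-close to the equator in $C^2$, the conormal equals $u+O(\eta)$. Hence the unit normal $\nu=u_x\wedge u_y/|u_x|^2$ equals $e_3+O(\eta)$ on $\partial B$, and the total geodesic curvature of the boundary is $2\pi+O(\eta)$.

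Let $K$ be the Gauss curvature and let $n$ be the total order of the branch points. The Gauss-Bonnet formula for branched surfaces, see \cite[Section 2.11]{DHT}, gives
\[
\int_BK\,dA=2\pi n+O(\eta).
\]
Since $K\le H^2\le\eta^2$, we find $n=0$ and $\int_B|\nabla\nu|^2=\int_B(4H^2-2K)\,dA=O(\eta)$. The Weingarten equations read $\nu_x=\nu\wedge\nu_y-2H(u)u_x$ and $\nu_y=-\nu\wedge\nu_x-2H(u)u_y$. Hence
\[
\Delta\nu=2\nu_x\wedge\nu_y-2\dv(H(u)\nabla u),\qquad|\dv(H(u)\nabla u)|\le C\eta\,\Delta|u|^2 .
\]
Proposition \ref{wente} and the maximum principle now give $\nu=e_3+O(\eta)$ on $\overline B$.

So $(u_1,u_2)$ has positive Jacobian on $\overline B$ and maps $\partial B$ bijectively onto the projection of $\Gamma$. By degree theory it is a diffeomorphism onto the domain $\overline\Omega\subset\overline B$ bounded by this projection. Thus $u$ parametrizes the graph of a function $\psi$ with $|\nabla\psi|\le1$ and
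\[
\dv\frac{\nabla\psi}{\sqrt{1+|\nabla\psi|^2}}=2H(\cdot,\psi)\qquad\text{in }\Omega .
\]
Two such functions have the same boundary values. Testing with their difference gives $\|\nabla(\psi-\psi')\|_2^2\le C\eta\|\psi-\psi'\|_2^2$, so $\psi=\psi'$ by Poincar\'e's inequality. Finally, two conformal parametrizations of this graph with the same orientation differ by an automorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\cH_\eps$ from Lemma \ref{field} and put $s=c_0\eps\le1/4$. A solution exists by Hildebrandt \cite{Hi1} and standard boundary regularity. Let $u$ be any solution. The function $\Psi=u_z\cdot u_z$ is holomorphic, and $4\re(z^2\Psi)=|u_r|^2-|\gamma'|^2$ has mean value zero on $\partial B$. Hence $\int_{\partial B}|\nabla u|^2\le2s^2$. Carleman's inequality $4\pi\int_B|\Psi|^2\le(\int_{\partial B}|\Psi|)^2$, see \cite{Ca}, gives $\|\Psi\|_2\le Cs^2$.

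Let $q=F+s\bar z$, where $F$ is holomorphic with $F'=-\Psi/s$. Then $v=(u,q)\colon\overline B\to\R^5$ is conformal, $|\Delta v|\le2|\nabla v|^2$ and $\|\nabla q\|_2\le Cs$. By \eqref{flux},
\[
\int_{\{|u|\le1\}}|\nabla v|^2\le C\Big(\frac s\eps+s^2\Big)<\frac\pi{8e}
\]
if $c_0$ is small. As before, Proposition \ref{basic}(iii) gives $|u|<1/2$, and then \eqref{maxp} gives $|u|\le s$ and $\Delta|u|^2\ge|\nabla u|^2$.

Let $u'$ be another solution and put $\ph=u-u'$. Testing the last inequality with $|\ph|^2$ yields $\int|\ph|^2|\nabla u|^2\le16s^2\int|\nabla\ph|^2$, and likewise for $u'$. Since
\[
|\Delta\ph|\le C|\ph||\nabla u|^2+C|\nabla\ph|(|\nabla u|+|\nabla u'|),
\]
we obtain $\|\nabla\ph\|_2^2\le Cs\|\nabla\ph\|_2^2$. So $\ph=0$ if $c_0$ is small.
\end{proof}

We turn to Theorem \ref{thm3}. From now on $\Gamma$ is nonplanar, and we write
\[
\delta=H_0,\qquad\eps=a\delta,\qquad\ell=|\log\delta|,\qquad0<\delta\le a\le1 .
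\]
The constants $C$ and those in $O(\cdot)$ depend only on $\Gamma$. We first choose $a$ small and then $\delta$ small. The symbol $o(\cdot)$ refers to $\delta\to0$ and is uniform in $H$ and in the maps involved.

Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $\BB_8$ and support in $\BB_{10}$. Put
\[
k(p)=\chi(p)\big(\delta^{-1}H(p/\delta)-1\big),\qquad Q(p)=e_1\int_0^{p_1}k(s,p_2,p_3)\,ds .
\]
Then $|k|\le\eps$ and $|Q|\le10\eps$. The rescaled energy functional is
\[
E(u)=D(u)+2V(u)+P(u),\qquad P(u)=2\int Q(u)\cdot u_x\wedge u_y .
\]
Its derivative in a direction $\ph\in W_0^{1,2}\cap L^\infty$ is
\[
E'(u)\ph=\int\nabla u\cdot\nabla\ph+2\int(1+k(u))\,\ph\cdot u_x\wedge u_y .
\]
The same formula holds for maps on $\CC$, with no boundary condition. We integrate the derivative of $P$ along the segment from $u$ to $u'$ and use that $k$ is supported in $\BB_{10}$. For maps on $\CC$ this gives
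\begin{equation}\label{Pdiff}
|P(u')-P(u)|\le C\eps\int_\CC\min\{1,|u'-u|\}\big(|\nabla u|^2+|\nabla u'|^2\big).
\end{equation}

We consider $E$ on the maps $u=\delta h+w$ with $h\in\cC$ and $w\in\cW$, equipped with the $W^{1,2}$-topology. This decomposition is unique, $D(u)=\delta^2D(h)+D(w)$, and
\begin{equation}\label{split}
E(u)=D(u)+2V(w)+2\delta T(h,w,w)+2\delta^2T(h,h,w)+2\delta^3V(h)+P(u).
\end{equation}
Since $|h|\le1$, and $|w|\le11$ wherever $k(u)\ne0$, we have
\begin{equation}\label{crude}
|E(u)-D(u)-2V(w)|+|E'(u)w-2D(w)-6V(w)|\le C\delta D(u).
\end{equation}
If $V(w)<0$, we define the radius $t(u)>0$ and the interaction $g(u)$ by
\[
V(w)=-\frac{4\pi}3t(u)^3,\qquad g(u)=-\frac{T(h,w,w)}{t(u)^2}.
\]
The functions $E$, $t$ and $g$ are continuous and invariant under automorphisms of $B$. Moreover, $g$ does not change when $w$ is multiplied by a positive number.

\begin{lemma}\label{expansion}
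Let $u=\delta h+w$ with $t(u)=1$. Suppose that $w(\rho\,\cdot)=U+v$, where $U=U_R$ and $N:=\|\nabla v\|_2\le1$. Then $\rho\le\min\{N,1/4\}$ and
\begin{align}
g(u)&=2\pi\rho\,\Lambda(h,R)+O(\rho^{3/2}+N^2),\label{gexp}\\
E(u)&=\big(1+O(\delta+N)\big)\delta^2D(h)+\cF(v)-2\delta g(u)+O(\eps\delta),\label{Eexp}
\end{align}
where $\cF(v)=D(U+v)+2V(U+v)+P(U+v)$. Furthermore, there is a continuous map $v_0$ vanishing for $|z|\ge1/\rho$ such that
\begin{equation}\label{v0}
D(v_0)\le D(v),\qquad\|v_0-v\|_\sigma\le C\rho^{3/2},\qquad\|v\|_\sigma\le C|\log\rho|^{1/2}N .
\end{equation}
\end{lemma}

\begin{proof}
For $|z|\ge1/\rho$ we have $v=-U$. So $N^2\ge8\pi\rho^2/(1+\rho^2)$, which gives the bound on $\rho$. Put $\psi=U$ for $|z|\ge1/\rho$, and let $\psi=2\rho^2(1+\rho^2)^{-1}R(x,y,-1)$ be its harmonic extension for $|z|<1/\rho$. Then $|\psi|\le2\rho$ and $\|\psi\|_\sigma\le C\rho^{3/2}$. The map $v_0=v+\psi$ satisfies $D(v)=D(v_0)+D(\psi)$. Together with \eqref{P1}, this proves \eqref{v0}.

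Since $\int w_x\wedge w_y=0$, we have
\[
g(u)=-\int_{\{|z|<1/\rho\}}\tilde h\cdot(U+v)_x\wedge(U+v)_y,\qquad\tilde h(z)=h(\rho z)-h(0).
\]
Here $|\tilde h(z)|\le C\rho|z|\le C$, because $h$ is harmonic and $|h|\le1$. So the terms containing $v$ contribute $O(\rho|\log\rho|^{1/2}N+N^2)$. The remaining term is $\int_{\{|z|<1/\rho\}}\tilde h\cdot R\omega\,d\sigma$. By orthogonality on circles, only the linear part $\rho(xh_x(0)+yh_y(0))$ of $\tilde h$ contributes to it. As $\int_\CC x\omega_1\,d\sigma=\int_\CC y\omega_2\,d\sigma=2\pi$, this term equals $2\pi\rho\Lambda(h,R)+O(\rho^3)$. This proves \eqref{gexp}.

Next, $w(\rho\,\cdot)=(U-\psi)+v_0$ and $|(U-\psi)(z/\rho)|\le C\rho/|z|$ in $B$. Using $|\nabla h|^2\le CD(h)$ for $|z|\le1/2$ for the first summand, and \eqref{W} for the second, we get $|T(w,h,h)|\le CND(h)$. Also $|V(h)|\le D(h)$. Extending $h$ to $\CC$ by reflection in $\partial B$ and applying \eqref{Pdiff}, we find $|P(u)-P(w)|\le C\eps\delta+C\eps\delta^2D(h)$. Now \eqref{Eexp} follows from \eqref{split}.
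\end{proof}

Fix a smooth function $0\le\chi_0\le1$ on $\CC$ with $\chi_0=1$ for $|z|\le1/2$ and $\chi_0=0$ for $|z|\ge1$. There is an absolute constant $C_*$ such that $D\big((1-\chi_0(\rho\,\cdot))U\big)\le C_*\rho^2$ for $\rho\le1$. With $\lambda$ from Lemma \ref{class}, we fix $b\in(0,1/2)$ such that $C_*b\le\lambda$, and we set $\kappa=\lambda b/4$. These numbers depend only on $\Gamma$. We define
\[
\cA=\{u=\delta h+w:V(w)<0,\ g(u)\ge\kappa\delta\},\qquad\cS=\{u\in\cA:t(u)=1\},\qquad m=\inf_\cS E .
\]
The central step is to show that almost minimizers on $\cS$ stay away from the constraint $g=\kappa\delta$.

\begin{proposition}\label{interior}
We have $m=4\pi/3+O(\delta)$. If $u=\delta h+w\in\cS$ and $E(u)\le m+\kappa\delta^2$, then $g(u)\ge3\kappa\delta$. Moreover, after composing $u$ with an automorphism, $w(\rho\,\cdot)=U_R+v$ with
\begin{equation}\label{apriori}
\rho\ge\delta/C,\qquad\delta^2D(h)+\|\nabla v\|_2^2+\big(D(w)-4\pi\big)\le\delta^{7/4}.
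\end{equation}
\end{proposition}

\begin{proof}
We first derive an upper bound for $m$. Fix $R$ and let $U=U_R$. Call two maps $v,v'$ on $\CC$ \emph{close} if
\[
\|\nabla v\|_2+\|\nabla v'\|_2=O(\delta^{7/8})\qquad\text{and}\qquad\|v-v'\|_\sigma=O(\delta^{5/4}).
\]
For such maps, \eqref{W}, \eqref{bubble} and \eqref{Pdiff} give
\begin{equation}\label{close}
V(U+v')-V(U+v)=O(\delta^{5/4}),\qquad\cF(v')-\cF(v)=D(v')-D(v)+O(\delta^{17/8}).
\end{equation}
Suppose that $V(U+v)=-4\pi/3$, and that $v_1$ is continuous, is close to $v$ and vanishes for $|z|\ge1/(2b\delta)$. We claim that
\begin{equation}\label{compare}
m\le\delta^2d+\cF(v)+D(v_1)-D(v)-12\kappa\delta^2+C\eps\delta+o(\delta^2).
\end{equation}
To see this, let $v_2=v_1-(1-\chi_0(b\delta\,\cdot))U$. This map is close to $v$. The supports of its two summands do not overlap, so $D(v_2)\le D(v_1)+4\kappa\delta^2$. By \eqref{close} there is $s=1+O(\delta^{5/4})$ such that $U+v':=s(U+v_2)$ satisfies $V(U+v')=-4\pi/3$. Since $\|v_1\|_\sigma\le C$ by \eqref{P1}, the map $v'$ is also close to $v$, and $D(v')=D(v_2)+o(\delta^2)$. Consider
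\[
u'=\delta h_R+(U+v')\big(\cdot/(b\delta)\big).
\]
By \eqref{gexp}, $g(u')\ge2\pi\lambda b\delta-o(\delta)\ge8\kappa\delta$. So $u'\in\cS$, and \eqref{compare} follows from \eqref{Eexp} and \eqref{close}. Taking $v=v_1=0$, we get in particular
\begin{equation}\label{upper}
m\le\frac{4\pi}3+P(U_R)+C\delta^2\qquad\text{for every }R\in SO(3).
\end{equation}
On $\cS$, \eqref{crude} gives $E(u)\ge(1-C\delta)D(u)-8\pi/3$, and $D(u)\ge4\pi$. Hence $m=4\pi/3+O(\delta)$.

Now let $u$ be as in the statement. The last inequality for $E$ gives $D(w)\le4\pi+C\delta$. We represent $w$ as in Proposition \ref{stability} and put $N=\|\nabla v\|_2$, so that $N^2\le C(D(w)-4\pi)\le C\delta$. By \eqref{gexp},
\begin{equation}\label{gbound}
\kappa\delta\le g(u)\le C(\rho+N^2)\le CN .
\end{equation}
We compare \eqref{Eexp} with \eqref{upper} for the same $R$. We have $\cF(v)=4\pi/3+(D(w)-4\pi)+P(U+v)$, and the term $2\delta g(u)\le C\delta N$ can be absorbed by Young's inequality. Therefore
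\begin{equation}\label{boot}
Z:=\delta^2D(h)+N^2+\big(D(w)-4\pi\big)\le C|P(U+v)-P(U)|+C\delta^2 .
\end{equation}
The right-hand side is at most $C\eps$. So \eqref{gbound} gives $\kappa\delta\le C\rho+Ca\delta$, and $\rho\ge\delta/C$ if $a$ is small. With this information, \eqref{Pdiff} and \eqref{v0} yield $|P(U+v)-P(U)|\le C\eps\ell^{1/2}N$. Inserting this in \eqref{boot}, we obtain
\begin{equation}\label{fine}
Z\le C(\delta^2+\eps^2\ell),
\end{equation}
which proves \eqref{apriori}.

It remains to estimate $g(u)$ from below. We shrink the support of the map $v_0$ of Lemma \ref{expansion}, spreading the change over an annulus of modulus comparable to $\ell$. This compensates the factor $\ell$ in \eqref{fine}. Put
\[
\theta=\max\left\{1,\frac{\log(\delta^{1/2}/\rho)}{\log(\delta^{1/2}/(2b\delta))}\right\},\qquad v_1(z)=v_0\Big(z\max\big\{1,(\delta^{1/2}|z|)^{\theta-1}\big\}\Big).
\]
Then $v_1=0$ for $|z|\ge1/(2b\delta)$, and $\theta\le1+C/\ell$ because $\rho\ge\delta/C$. The change of variables is $\theta$-quasiconformal, so $D(v_1)\le\theta D(v_0)\le\theta D(v)$. By \eqref{fine},
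\[
D(v_1)-D(v)\le C\eps^2+o(\delta^2).
\]
Since $v_1=v_0$ for $|z|\le\delta^{-1/2}$, it follows from \eqref{P2} and \eqref{v0} that $v_1$ is close to $v$. So \eqref{compare} applies. On the other hand, \eqref{Eexp} and $D(h)\ge d$ give
\[
m+\kappa\delta^2\ge E(u)\ge\delta^2d+\cF(v)-2\delta g(u)-C\eps\delta-o(\delta^2).
\]
Combining the two inequalities, we get $2g(u)\ge(11\kappa-Ca-o(1))\delta\ge6\kappa\delta$.
\end{proof}

A continuous path $\gamma\colon[0,1]\to\cA$ is called \emph{admissible} if $t(\gamma(0))\le1/2$ and $t(\gamma(1))\ge2$. We define
\[
c=\inf_{\gamma\text{ admissible}}\ \max_{s\in[0,1]}E(\gamma(s)),\qquad\cA_0=\{u\in\cA:1/2\le t(u)\le2,\ E(u)\le c+\eps^2\}.
\]

\begin{lemma}\label{level}
We have $m\le c\le m+C\eps^2$, and $D\le C$ on $\cA_0$. If $u=\delta h+w\in\cA_0$ and $|E'(u)w|\le\eps$, then $t(u)=1+O(\delta)$ and Proposition \ref{interior} applies to $\delta h+w/t(u)$. In particular, $g(u)\ge3\kappa\delta$.
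\end{lemma}

\begin{proof}
Every admissible path meets $\cS$, so $c\ge m$. For $\hat u=\delta h+\hat w\in\cS$ with $D(\hat u)\le C$, we write
\[
f(s):=E(\delta h+s\hat w)=f_0(s)+P(\delta h+s\hat w),\qquad1/2\le s\le2 .
\]
The last term has derivative $O(\eps)$, and by \eqref{split},
\[
f_0(s)=f_0(0)+2\delta^2T(h,h,\hat w)\,s+\big(D(\hat w)-2\delta g(\hat u)\big)s^2-\frac{8\pi}3s^3 .
\]
If $E(\hat u)\le m+\kappa\delta^2$, then \eqref{apriori} and \eqref{gbound} give $|f_0'(1)|\le C\delta^{7/4}\le\eps$ and $f_0''(1)=-8\pi+O(\delta)$. Expanding the cubic at $s=1$, we get
\[
f(s)\le f(1)+C\eps|s-1|-(s-1)^2\le E(\hat u)+C\eps^2 .
\]
The segment $s\mapsto\delta h+s\hat w$ is an admissible path, so $c\le m+C\eps^2$. The bound for $D$ on $\cA_0$ follows from \eqref{crude}.

Now let $u$ be as in the statement, $t=t(u)$ and $\hat w=w/t$. By \eqref{crude}, $D(w)=4\pi t^3+O(\delta)$ and $E(u)\ge4\pi t^3/3-C\delta$. Since $D(w)\ge4\pi t^2$ and $E(u)\le4\pi/3+C\delta$, we find $t=1+O(\delta)$ and $D(\hat w)=4\pi+O(\delta)$. So $f_0$ is concave between $t$ and $1$, and $|f_0'(t)|\le C\eps$. Therefore
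\[
f(1)\le f(t)+C\eps\delta\le m+Ca\delta^2\le m+\kappa\delta^2
\]
if $a$ is small.
\end{proof}

For $\xi=(\tau,\ph,\mu)\in\R\times C_c^\infty(B,\R^3)\times C_c^\infty(B,\CC)$ and $u=\delta h+w$, we put
\[
\|\xi\|=|\tau|+\|\nabla\ph\|_2+\|\ph\|_\infty+\|\mu\|_\infty,\qquad\cL_u(\xi)=E'(u)(\tau w+\ph)-4\re\int_B\mu\,u_z\cdot u_z .
\]
The dual norm $\|\cL_u\|$ is invariant under automorphisms of $B$. For fixed $\xi$, the map $u\mapsto\cL_u(\xi)$ is continuous, by \eqref{W} and because $k(u)w$ is uniformly bounded.

\begin{proposition}\label{sequence}
There are $u_n\in\cA_0$ such that $E(u_n)\to c$ and $\|\cL_{u_n}\|\to0$.
\end{proposition}

\begin{proof}
In this proof $C'$ denotes constants that may depend on $\delta$ and $H$. For $u\in\cA_0$ and small $\xi$, let $u^\xi=(u+\tau w+\ph)\circ G^\mu$. We claim that
\begin{equation}\label{taylor}
E(u^\xi)\le E(u)+\cL_u(\xi)+C'\|\xi\|^2,\qquad|t(u^\xi)-t(u)|+|g(u^\xi)-g(u)|\le C'\|\xi\|^{1/2}.
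\end{equation}
The functionals $V$ and $P$ are invariant under $G^\mu$. The function $k$ is Lipschitz, and $w$ is uniformly bounded at all points where the segment from $u$ to $u+\tau w+\ph$ meets the support of $k$. So the first inequality follows from \eqref{W} and \eqref{beltrami}. For the second, write $h\circ G^\mu=h'+r$ with $h'\in\cC$ and $r\in\cW$, and let $K=(1+\|\mu\|_\infty)/(1-\|\mu\|_\infty)$. We have $D(h\circ G^\mu)\le KD(h)$ and, by Dirichlet's principle, $D(h)\le KD(h')$. Hence $D(r)\le(K-K^{-1})D(h)\le C'\|\xi\|$. The $\cW$-component of $u^\xi$ is $((1+\tau)w+\ph)\circ G^\mu+\delta r$. The second inequality now follows from \eqref{W} and the invariance of $T$ under $G^\mu$.

Suppose that the proposition fails. Then there is $\beta_0\in(0,\eps^2)$ such that $\|\cL_u\|>\beta_0$ for all $u\in\cA_0$ with $|E(u)-c|\le\beta_0$. Let $0<\beta<\beta_0$ and take an admissible path $\gamma$ with $E\circ\gamma\le c+\beta^2$. Passing to a subpath, we may assume that it lies in $\cA_0$, with $t(\gamma(0))=1/2$ and $t(\gamma(1))=2$. For each $s$ in the compact set $I=\{E\circ\gamma\ge c-\beta_0\}$ we choose $\xi_s$ with $\|\xi_s\|\le1$ and $\cL_{\gamma(s)}(\xi_s)<-\beta_0$ as follows. Write $u=\gamma(s)=\delta h+w$.
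\begin{enumerate}
\item[(a)] If $|E'(u)w|>\beta_0$, we take $\xi_s=(\pm1,0,0)$.
\item[(b)] Otherwise we take any such $\xi_s$. By Lemma \ref{level}, $g(u)>2\kappa\delta$ and $|t(u)-1|<1/4$.
\end{enumerate}
The inequality $\cL_{\gamma(\cdot)}(\xi_s)<-\beta_0$, and in case (b) the inequalities for $g$ and $t$, persist on a neighborhood of $s$. We cover $I$ by finitely many of these neighborhoods and assign the vector $0$ to $[0,1]\setminus I$. A partition of unity gives a continuous map $s\mapsto\xi(s)$ into a finite-dimensional space such that $\|\xi(s)\|\le1$, $\cL_{\gamma(s)}(\xi(s))\le0$ on $[0,1]$, and $\cL_{\gamma(s)}(\xi(s))\le-\beta_0$ on $I$.

The path $\tilde\gamma(s)=\gamma(s)^{\beta\xi(s)}$ is continuous. If $\beta$ is small, then \eqref{taylor} gives
\[
\max E\circ\tilde\gamma\le\max\{c+\beta^2-\beta_0\beta,\ c-\beta_0\}+C'\beta^2<c .
\]
We check that $\tilde\gamma$ is admissible. Where a vector of type (b) contributes to $\xi(s)$, we have $\tilde\gamma(s)\in\cA$ by \eqref{taylor}. At all other $s$, including $s=0$ and $s=1$, we have $\xi(s)=(\tau(s),0,0)$, so $g$ is unchanged. By \eqref{crude},
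\[
E'(u)w\ge\pi-C\delta>0\quad\text{at }u=\gamma(0),\qquad E'(u)w\le2E(u)-\frac{64\pi}3+C\delta<0\quad\text{at }u=\gamma(1).
\]
Hence $\tau(0)\le0\le\tau(1)$. So $\tilde\gamma$ is admissible, which contradicts the definition of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $u_n=\delta h_n+w_n$ be given by Proposition \ref{sequence}. Then, by approximation,
\begin{equation}\label{PS}
\|(u_n)_z\cdot(u_n)_z\|_1\to0,\qquad E'(u_n)w_n\to0,\qquad E'(u_n)\ph_n\to0
\end{equation}
for every sequence $\ph_n$ that is bounded in $W_0^{1,2}\cap L^\infty$. By Lemma \ref{level}, for large $n$ and after composing with automorphisms,
\[
w_n(\rho_n\,\cdot)=t_n(U_{R_n}+v_n),\qquad t_n=1+O(\delta),\qquad\delta/C\le\rho_n\le\|\nabla v_n\|_2\le\delta^{7/8},
\]
and $\delta^2D(h_n)\le\delta^{7/4}$. By \eqref{gexp}, $\kappa\delta\le C\rho_n|\nabla h_n(0)|+C\delta^{5/4}$, so Lemma \ref{class}(i) applies. Along a subsequence, $h_n\to h\in\cC$ uniformly, $w_n\rightharpoonup w$ in $W^{1,2}_0$, and $t_n,\rho_n,R_n$ converge. Put $u=\delta h+w$ and $\eta_n=w_n-w$. The gradients of $t_nU_{R_n}(\cdot/\rho_n)$ converge in $L^2$, so
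\begin{equation}\label{defect}
\vartheta:=\limsup_{n\to\infty}\|\nabla\eta_n\|_2\le C\delta^{7/8}.
\end{equation}

We first show that $|u|\le8$, by a De Giorgi iteration. Put
\[
J(r)=\limsup_{n\to\infty}\int_{\{|u_n|>r\}}|\nabla u_n|^2 .
\]
If $|u_n(\rho_nz)|>4$, then $|v_n(z)|>1$. By \eqref{v0}, $\sigma(\{|v_n|>1\})\le C\ell\delta^{7/4}$. Hence $J(4)\le C\ell\delta^{7/4}$. Let $4\le r-s<r+s\le8$ and $\zeta_n=(1-r/|u_n|)_+u_n$. The sequence $\zeta_n-w_n$ is bounded in $W^{1,2}_0\cap L^\infty$, so $E'(u_n)\zeta_n\to0$ by \eqref{PS}. Pointwise we have $|\nabla\zeta_n|\le|\nabla u_n|\mathbf 1_{\{|u_n|>r\}}$ and
\[
\nabla u_n\cdot\nabla\zeta_n+2k(u_n)\,\zeta_n\cdot(u_n)_x\wedge(u_n)_y\ge(1-10\eps)\Big(1-\frac r{|u_n|}\Big)_+|\nabla u_n|^2 .
\]
Let $\Theta\colon\R^3\to\R^3$ vanish on $\BB_{r-s}$, equal the identity outside $\BB_r$, and have Lipschitz constant at most $C/s$. Then $T(\zeta_n,u_n,u_n)=T(\zeta_n,\Theta(u_n),\Theta(u_n))$, and \eqref{W} yields
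\[
J(r+s)\le Cs^{-3}J(r-s)^{3/2}.
\]
For $r_j=8-2^{2-j}$ this reads $J(r_{j+1})\le C8^jJ(r_j)^{3/2}$. Since $J(r_0)=J(4)$ is small, $J(r_j)\to0$. Thus $J(8)=0$, so $(|u_n|-8)_+\to0$ in $W^{1,2}_0$ and $|u|\le8$.

Next we show that $\vartheta=0$. Since $w$ is bounded, \eqref{PS} gives $E'(u_n)\eta_n\to0$. Write $u_n=u+\eta_n+q_n$, where $q_n=\delta(h_n-h)$ is harmonic, bounded in $W^{1,2}$ and tends to $0$ uniformly. We examine the three terms of $E'(u_n)\eta_n$.

First, $\int\nabla u_n\cdot\nabla\eta_n-\|\nabla\eta_n\|_2^2=\int\nabla w\cdot\nabla\eta_n\to0$.

Second, $T(\eta_n,u,y_n)\to0$ whenever $y_n$ is bounded in $W^{1,2}$. For smooth $u$ this holds because $\eta_n\to0$ in $L^2$, and the general case follows by density and \eqref{W}. Also $T(q_n,\eta_n,2\eta_n+q_n)\to0$ by uniform convergence. Therefore
\[
\limsup_{n\to\infty}|T(\eta_n,u_n,u_n)|=\limsup_{n\to\infty}|T(\eta_n,\eta_n,\eta_n)|\le C\vartheta^3 .
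\]

Third, the term containing $k$ is bounded in absolute value by
\[
C\eps\int_B\min\{1,|\eta_n|\}\big(|\nabla u|^2+|\nabla q_n|^2+|\nabla\eta_n|^2\big).
\]
The part with $\nabla u$ tends to $0$ by dominated convergence. Testing $\Delta q_n=0$ with $|\eta_n|q_n$ gives
\[
\int_B|\eta_n||\nabla q_n|^2\le\|q_n\|_\infty\|\nabla q_n\|_2\|\nabla\eta_n\|_2\to0 .
\]

Altogether, $\vartheta^2\le C(\vartheta+\eps)\vartheta^2$. By \eqref{defect} the factor $C(\vartheta+\eps)$ is smaller than $1$, so $\vartheta=0$.

Thus $u_n\to u$ in $W^{1,2}_{\mathrm{loc}}(B)$. By \eqref{PS}, $u$ is conformal and solves $\Delta u=2(1+k(u))u_x\wedge u_y$ weakly. As $|u|\le8$, we have $1+k(u)=\delta^{-1}H(u/\delta)$. The map $u/\delta$ has the same trace as $h$, so it solves \eqref{problem} by Proposition \ref{basic}(i). Finally, $V(w)=-4\pi/3+O(\delta)$, $D(w)=4\pi+O(\delta)$ and $3|V(w)|\le\|w\|_\infty D(w)$. Hence $\|u/\delta\|_\infty\ge\delta^{-1}-C>1$, and the solution is large.
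\end{proof}

\end{document}
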